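\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ZR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ZE}{\mathbb E}
\newcommand{\ZP}{\mathbb P}
\newcommand{\cl}{\mathcal L}
\newcommand{\cw}{\mathcal W}
\newcommand{\cg}{\mathcal G}
\newcommand{\ck}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cost}{\operatorname{cost}}

\title{The sharp two-ends Furstenberg inequality in three dimensions}
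\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how small the union of direction-separated $\de$-tubes in $\ZR^3$ can be when the tubes carry an arbitrary two-ends shading of density $\la$. The optimal factor in front of the total volume of the shadings is $\la\max\{\la,\de/\la\}^{1/3}$. Thus the two-ends Furstenberg conjecture of Wang and Wu holds in $\ZR^3$ with the exponent $4/3$ in place of $1$, and with no smaller exponent. It follows that $s$-Furstenberg sets in $\ZR^3$ have Hausdorff dimension at least $1+2s-\frac13\min\{s,1-s\}$. The proof uses entropy and the multilinear Kakeya inequality. It also gives a new proof of the Kakeya maximal conjecture in $\ZR^3$.
\end{abstract}

\maketitle

Let $\cl$ be a finite set of lines meeting the unit ball. A \emph{shading} assigns to each $\ell\in\cl$ a union $Y(\ell)$ of $\de$-balls in $N_\de(\ell)\cap B(0,1)$. We write $E_\cl=\bigcup_\ell Y(\ell)$. The shading is \emph{$\la$-dense} if each $Y(\ell)$ fills a proportion at least $\la$ of its tube. For $0<\e_2<\e_1<1$, it is \emph{$(\e_1,\e_2)$-two-ends} if each piece of the tube of length $\de^{\e_1}$ contains a proportion $\lesssim\de^{\e_2}$ of $Y(\ell)$. Wang and Wu \cite{WW} posed the following conjecture and showed that it implies Stein's restriction conjecture.

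\begin{conjecture}\label{conj}
Suppose that the lines of $\cl$ lie in $\ZR^d$ and have $\de$-separated directions, and that $Y$ is $\la$-dense and $(\e_1,\e_2)$-two-ends. Then
\[
|E_\cl|\ge c_\e\de^{\e+O(\e_1)}\la^{\frac{d-1}2}\sum_\ell|Y(\ell)|.
\]
\end{conjecture}

We give the complete answer for $d=3$.

\begin{theorem}\label{main}
Under the hypotheses of Conjecture \ref{conj} with $d=3$, for every $\e>0$,
\begin{equation}\label{main-est}
|E_\cl|\ge c_{\e,\e_1,\e_2}\,\de^{\e+\e_1}\,\la\max\{\la,\de/\la\}^{1/3}\sum_{\ell\in\cl}|Y(\ell)|.
\end{equation}
Separation of directions may be replaced by the Katz--Tao convex Wolff axiom: each $a\times b\times2$ box with $\de\le b\le a$ contains $\lesssim ab\de^{-2}$ of the tubes.
\end{theorem}

\noindent For every $\la$, the estimate \eqref{main-est} is sharp up to a factor $\de^{O(\e_1)}$; see Proposition \ref{example}. In particular, the exponent $1$ predicted by Conjecture \ref{conj} has to be replaced by $4/3$.

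\subsection{Overview}

Wang and Wu proved Conjecture \ref{conj} in the plane, using the Furstenberg set estimate of Ren and Wang \cite{RW}. In $\ZR^3$ they obtained the factor $\de^{1/2}\la^{3/4}$, and from it the restriction estimate for $p>22/7$. Wang and Zahl \cite{WZ} then proved the Kakeya set conjecture in $\ZR^3$ (see also \cite{GWZ}), which gives the factor $\la^K$ for a large $K$. The Kakeya maximal theorem of OpenAI \cite{OAI1} gives $\la^2$, which is best possible for general shadings. The restriction conjecture for the sphere in $\ZR^3$ was proved by a different route in \cite{OAI2}. These results leave open how much the two-ends condition is worth in $\ZR^3$. Theorem \ref{main} improves on both $\de^{1/2}\la^{3/4}$ and $\la^2$ for all $\la<1$.

Our proof lengthens the shaded segments from $\de$ to $1$, and keeps them covered by planks whose total area is controlled. The scales are of two kinds: those at which the shading branches, and long gaps in which it does not. Branching scales cost nothing. A gap costs $4/3$ times its logarithmic length.

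\subsection{Tools for branching scales}

Orponen and Shmerkin \cite{OS}, and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, discovered that Furstenberg estimates have no loss when the shading is spread out at most scales. Their theorems cover lines in the plane. They do not cover lines in $\ZR^3$, where the directions through a point may lie in a plane that turns as the point moves along a line. We prove the estimate we need in Theorem \ref{branching}.

The mechanism is as follows. A bounded block of digits of the direction can be correlated with the position at only boundedly many scales. At the other scales, sliding along the lines through a point shows that the distribution of positions is almost invariant under a translation, and hence almost uniform in one direction. If the plane of directions turns, two slides give two independent translations. This way of passing from positive entropy to invariance is in the spirit of Host \cite{Host} and Hochman \cite{Hoch}. The selection of a convex set of maximal density is adapted from \cite{WZ}.

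\subsection{Tools for gaps}

In a gap we use three points on each line. If the planks at these points are transverse, the multilinear Kakeya inequality \cite{BCT,Guth}, applied in the space of lines, gives the exponent $4/3$. (For three-ends estimates in the plane, see \cite{DO}.) The extremal configuration combines Wolff's lattice example \cite{Wolff} with the contact structure that underlies the $\mathrm{SL}_2$ example of Katz and Zahl \cite{KZ}.

\subsection{Consequences}

\begin{corollary}\label{cor}
Let $0<s\le1$. Suppose that for every direction, $E\subset\ZR^3$ meets some line with that direction in a set of Hausdorff dimension at least $s$. Then
\[
\dim_HE\ge1+2s-\tfrac13\min\{s,1-s\}.
\]
\end{corollary}

The estimates of \cite{WW} and \cite{OAI1} give $(3+7s)/4$ and $3s$ respectively. The value conjectured in \cite{WW} is $1+2s$. We do not reach it, and by Proposition \ref{example} it cannot be reached using the two-ends condition alone.

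We use neither \cite{WZ} nor \cite{OAI1}. Without the two-ends condition our argument yields the factor $\la^2$, so it reproves the Kakeya set and maximal conjectures in $\ZR^3$.

\subsection{Outline of the paper and notations}

Section \ref{prelim} collects facts about entropy. Section \ref{sec-branch} treats branching scales, and Section \ref{sec-gap} treats gaps. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec-main}. The examples are in the appendix.

\smallskip

\noindent{\bf Notations:} Logarithms are to base $2$, and $\de=2^{-n}$. We write $H$ for Shannon entropy and $I$ for mutual information. Constants in $\lesssim$ and $O(\cdot)$ are absolute unless indicated. We may assume that $1/\e$ is a large integer. A line is a graph $\ell(t)=X+tV$ with $X,V\in\ZR^2$, and is identified with $Z=(X,V)\in\ZR^4$. We use the coordinates
\[
y(t)=\ell_1(t),\qquad\be=V_1,\qquad w(t,\theta)=\ell_2(t)-\theta\ell_1(t),\qquad d(\theta)=V_2-\theta V_1.
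\]
If $s=t'-t$ and $\phi=\theta-\theta'$, then
\begin{equation}\label{transport}
\begin{gathered}
y(t')=y(t)+s\be,\qquad d(\theta')=d(\theta)+\phi\be,\\
w(t',\theta')=w(t,\theta)+s\,d(\theta)+\phi\,y(t)+s\phi\be.
\end{gathered}
\end{equation}

\section{Preliminaries in entropy and incidence geometry}\label{prelim}

\begin{definition}
Let $J$ be an interval, $\ell_0$ a line, and $\mathcal R\subset\ZR^2$ a rectangle centered at $0$ with sides $a\ge b$. The set of lines $\ell$ with $\ell(t)-\ell_0(t)\in\mathcal R$ for all $t\in J$ is a {\bf plank over $J$}. It has {\bf shape} $(a,b)$, {\bf area} $ab$ and {\bf eccentricity} $a/b$. Its {\bf orientation} is the direction of the long side of $\mathcal R$.
\end{definition}

If $J'\supset J$ is $2^L$ times as long as $J$, then this plank is contained in a plank over $J'$ with rectangle $2^{L+1}\mathcal R$. We call the latter its \emph{extension}.

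In the next lemma, $\mathcal F$ is one of two families. The first consists of the compact convex subsets of $\ZR^2$, with size $\|K\|=|K+B(0,\de)|$. The second consists of the dyadic intervals of at least a given length, with size equal to length.

\begin{lemma}\label{greedy}
Let $0<\kappa\le1$, and let $A$ be a random variable with finitely many values in $K^0\in\mathcal F$. There is a function $K$ of $A$, with $A\in K\subset K^0$ and $K\in\mathcal F$, such that
\[
\ZP(A\in K'\mid K)\le(\|K'\|/\|K\|)^\kappa\quad\text{for }K'\subset K,\ K'\in\mathcal F,
\]
and $H(K)\le\kappa\,\ZE\log(\|K^0\|/\|K\|)+2$.
\end{lemma}

\begin{proof}
Choose $K\subset K^0$ to maximize (remaining mass in $K$)$/\|K\|^\kappa$. Assign it to the remaining values in $K$, remove these values, and repeat. Maximality gives the first claim. It also shows that the mass removed is at least $\mu(\|K\|/\|K^0\|)^\kappa$, where $\mu$ is the total remaining mass. Finally, the average of $\log(1/\mu)$ is at most $\int_0^1\log(1/u)\,du<2$.
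\end{proof}

Given a family of test sets $J$, put $\fm(A\mid C)=\ZE\sup_J\ZP(A\in J\mid C)$. We use three elementary facts.
\begin{enumerate}
\item $\fm$ does not increase when $C$ is replaced by a function of $C$.
\item If $C'$ has at most $k$ values for each value of $C$, then $\fm(A\mid C,C')\le k\,\fm(A\mid C)$.
\item If $\nu,\nu'$ are probability measures, $\nu(J)\le2^{-s}$, and $\nu'$ has relative entropy $D$ with respect to $\nu$, then
\begin{equation}\label{KL}
\nu'(J)\le(D+1)/s.
\end{equation}
\end{enumerate}

We write $[A]_\rho$ for the cell containing $A$ in a grid of side $\rho$. Each grid is translated by its own independent, uniformly distributed vector, and all entropies are conditioned on these vectors. Suppose that $C$ does not involve the grid in question and determines $A$ up to an error $O(2^{-R}\rho)$. Then the cell is ambiguous with probability $O(2^{-R})$, so
\begin{equation}\label{shift}
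H([A]_\rho\mid C)\lesssim2^{-R}.
\end{equation}

\begin{lemma}\label{invariance}
Let $F$ be a bounded random vector in $\ZR^d$ with $d\le3$, and let $\Pi$ be the projection to the first $k\le2$ coordinates. Let $a_1,\dots,a_k$ have norm $O(1)$ and satisfy $|\det(\Pi a_i)|\ge2^{-s}$, where $s\ge1$. Suppose that translation by each $a_i$ changes the law of $F$ by $O(2^{-3h/2})$ in total variation. Then
\[
H([\Pi F]_1\mid[F]_{2^h})\ge kh-O(s).
\]
\end{lemma}

\begin{proof}
Let $G=\sum n_ia_i$, where the $n_i$ are uniform in $\{1,\dots,2^h\}$ and independent of $F$. For fixed $f$, the variable $[f+G]_{2^h}$ has $O(1)$ values, and each value of $[\Pi(f+G)]_1$ has probability at most $2^{O(s)-kh}$. So the claim holds for $f+G$. By concavity of conditional entropy, it holds for $F+G$. The laws of $F$ and $F+G$ differ by $O(2^{-h/2})$. Since a large cell contains $2^{O(h)}$ small cells, the two conditional entropies differ by $O(1)$.
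\end{proof}

\section{A lossless estimate for branching shadings}\label{sec-branch}

\begin{definition}
A set $S$ of dyadic $2^{-n}$-intervals in $[0,1]$ is {\bf $M$-branching at scale $x\le n-M$} if the following holds. For all dyadic $J'\subset J$ of lengths $2^{-x-M}$ and $2^{-x}$, the interval $J'$ contains at most half of the members of $S$ in $J$.
\end{definition}

\begin{theorem}\label{branching}
For $\e>0$ and $M\ge1$ there is $\al>0$ such that the following is true for large $n$. Let $\nu$ be a probability measure on finitely many lines with $|Z|\lesssim1$. Suppose that $\nu(W)\le C_\nu ab$ for all planks $W$ over $[0,1]$ of shape $(a,b)$ with $\de\le b\le a\le1$. For each line, let $S(\ell)$ be a set of $N$ dyadic $\de$-intervals. Suppose that there is a set of at most $\e^6n$ exceptional scales, outside which every $S(\ell)$ is $M$-branching. Let $Y(\ell)\subset S(\ell)$ have at least $\de^\al N$ members. Then the lines, over their intervals in $Y(\ell)$, meet at least $\de^{O(\e)}C_\nu^{-1}N\de^{-2}$ dyadic $\de$-cubes.
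\end{theorem}

\begin{proof}
Choose $\al$ to be a negative power of $4$ with $M\sqrt\al\le\e^6$. Then choose a large power of two $m$, and put
\[
r=\sqrt\al\,m,\quad h=(1+1/\e)m,\quad R=8h,\quad R_1=4R/\al,\quad\De=\big\lceil n\sqrt{\log m/m}\,\big\rceil.
\]
Finally, $n$ is large in terms of all the other parameters.

The scales $x$ below run through a progression of difference $m$ that starts at some $x_0\in[0,m)$. By averaging, we choose $x_0$ so that $O(\e^6n/m)$ terms $x$ have more than half of $[x,x+r)$ exceptional. A \emph{step} is a passage from $x$ to $x+m$.

Let $Z$ have law $\nu$, let $T$ be uniform in $Y(Z)$, and let $P$ be the $\de$-cube containing the point of the line over the left endpoint of $T$. Let $T_x\supset T$ be the dyadic interval of length $2^{-x}$, with left endpoint $t_x$. Our goal is a lower bound for $I(Z;P)=H(P)-H(T\mid Z)$.

\medskip

\noindent{\bf Step 1: The plane of directions and its turning.}

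Apply Lemma \ref{greedy} with $\kappa=\e$ to the law of $V$ given $P$. This gives a convex set $K_0\ni V$ with $H(K_0\mid P)\lesssim\e n$. After a symmetry of the square, $K_0+B(0,\de)$ is comparable to a translate of $g_0[-1,1]^2$, where
\[
g_0=\begin{pmatrix}2^{-q}&0\\2^{-q}\theta&2^{-p}\end{pmatrix},\qquad0\le q\le p\le n,
\]
and $\theta\in[0,1)$ has $p-q$ binary digits. Write $\theta_u$ for $\theta$ truncated to $u$ digits. Put
\[
c(x)=\min\{p-q,\,n-q-x\}-2\De.
\]

We now define a nondecreasing random sequence $U(x)$. Let $\cg_x$ consist of $Z$, the symmetry, $q$, $p$, $T_x$, $\theta_{U(x)}$, and the values of $U$ up to $x$. Start with $U(x_0-m)=0$. At scale $x$, condition on $\cg_{x-m}$ and $T_x$, and put $u=\max\{c(x),U(x-m)\}$. Reveal $\al m$ further digits of $\theta$, stopping if depth $u$ is reached. Then apply Lemma \ref{greedy} with $\kappa=\al$ to $\theta$, using dyadic intervals of length at least $2^{-u}$ inside the interval just revealed. The resulting interval has length $2^{-U(x)}$.

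Let $x_1$ be the first $x$ with $U(x)\ge c(x)$, and keep $U$ constant from then on. Before $x_1$, the sequence $U$ increases by at least $\al m$ in each step. By Lemma \ref{greedy},
\begin{equation}\label{theta-frostman}
\ZP(\theta\in J\mid\cg_x)\le2^{-\al s}\quad\text{if $J$ is dyadic, }|J|=2^{-U(x)-s},\ 0\le s\le c(x)-U(x),
\end{equation}
and
\begin{equation}\label{theta-entropy}
\sum_xH\big(U(x),\theta_{U(x)}\mid\cg_{x-m},T_x\big)\lesssim\al n.
\end{equation}

Let $\La_0$ consist of the symmetry, $q$, $p$, the whole sequence $U$, and the last $2\De$ digits of $\theta$. There are $2^{O(n\log m/m)}$ possible sequences $U$. Hence
\[
H(\La_0)\lesssim\De,\qquad H(\La_0\mid P,K_0)\lesssim n\log m/m.
\]

\medskip

\noindent{\bf Step 2: A chain of convex sets.}

Put $\ck_0=(K_0,\La_0)$. We define $K_0\supset K_1\supset\cdots\supset K_{2^R+1}$, with matrices $g_j$ such that $K_j+B(0,\de)$ is comparable to a translate of $g_j[-1,1]^2$.

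Given $(P,\ck_j)$, cut $K_j$ into $O(2^{16R})$ convex pieces of diameter $2^{-8R}$ in the coordinates $g_j^{-1}V$. Reveal the piece containing $V$, and apply Lemma \ref{greedy} there with $\kappa=\e/2$. This gives $K_{j+1}$. Let $\ck_{j+1}$ consist of $\ck_j$, the piece, and $K_{j+1}$.

Put $\gamma_j=\log(\|K_0\|/\|K_j\|)$. The defining property of $K_0$ and the entropy bound of Lemma \ref{greedy} give
\[
\e\,\ZE\gamma_j\le H(\ck_j\mid P,K_0)\le\tfrac\e2\ZE\gamma_j+O(n\log m/m).
\]
Therefore $\ZE\gamma_j$ is much smaller than $\De$, and $H(\ck_j\mid P)\lesssim\e n$.

We may take $g_{j+1}=g_jh_{j+1}$, where $h_{j+1}$ has entries of size $O(1)$ with $\gamma_{j+1}-\gamma_j+O(1)$ binary digits. Let $\La_j$ consist of $\La_0$ and all $h_i,\lceil\gamma_i\rceil$ with $i\le j$. Then $\La_j$ is a function of $\ck_j$, and $H(\La_j)\lesssim\De$. Let $2^{-q_j}$ be the norm of the first row of $g_j$. It is determined by $\La_j$, and $q-O(1)\le q_j\le q+\gamma_j+O(1)$.

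\medskip

\noindent{\bf Step 3: Three ranges of scales.}

Let $x_2$ be the larger of $x_1$ and the last term not exceeding $n-p-2\De$. Let $x_3$ be the larger of $x_2$ and the last term not exceeding $n-q-2\De$. Let $B_x$ consist of $T_x$, $\theta_{U(x)}$, and the unit cell containing
\[
2^q\big(\be,\ 2^xy(t_x),\ 2^{U(x)}d(\theta_{U(x)}),\ 2^{x+U(x)}w(t_x,\theta_{U(x)})\big).
\]
Fix $j\ge1$ and a value of $\La_j$ with $\gamma_j\le\De$. In each of the following ranges that contains a step, we define a direction variable $b$, a position vector $F_x$, and an integer $k$.
\begin{enumerate}
\item[{\bf I.}] For $x_0\le x\le x_1$, let $b=2^{q_j}\be$ and $k=2$, and let
\[
F_x(t,\theta')=2^{q_j}\big(2^xy(t),\ 2^{x+U(x)}w(t,\theta'),\ 2^{U(x)}d(\theta')\big).
\]
\item[{\bf II.}] For $x_1\le x\le x_2$, let $b=g_j^{-1}V$, $k=2$ and $F_x(t)=2^xg_j^{-1}\ell(t)$.
\item[{\bf III.}] For $x_2\le x\le x_3$, let $b=2^{q_j}\be$, $k=1$ and $F_x(t)=2^{q_j+x}y(t)$.
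\end{enumerate}
Let $\tau_x=(T_x,\theta_{U(x)})$, and adjoin $B_{x_2}$ to $\tau_x$ in range III. If range II contains a step, then $U(x_1)\ge p-q-2\De$, so $\tau_x$ and $\La_j$ determine $g_j$ there. Without an argument, $F_x$ is evaluated at $(t_x,\theta_{U(x)})$. Define
\begin{gather*}
C_x=(\tau_x,[b]_1,[F_x]_{2^R}),\qquad W_x=(\tau_x,[b]_1,[F_x]_{2^h}),\\
\xi=[b]_{2^{-4R}},\qquad\widehat Z_x=(\xi,[F_x]_{2^{-4R}}).
\end{gather*}
The grids for $b$ do not depend on $x$. We identify $\xi$ with the center of its cell. Let $\si_x=(t_{x+4R},\theta_{U(x)+4R})$ in range I, and let $\si_x=t_{x+4R}$ in the other ranges. Call $x$ \emph{interior} if $x+R_1$ is less than the right endpoint of its range.

The following facts are consequences of \eqref{transport}.
\begin{enumerate}
\item[(a)] $C_x$, $W_x$ and $\widehat Z_x$ are functions of $(Z,T_x,\theta_{U(x)})$.
\item[(b)] Given $(P,\ck_j)$, each of $C_x$ and $W_x$ has $O(1)$ values. Indeed, $b$ is known up to $O(1)$. The margins $2\De$ ensure that position is never measured more finely than $\de$, and that in range I the slope $d$ is never measured more finely than $2^{-p}$.
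\item[(c)] $H(W_x\mid W_{x+m})\lesssim1$ within each range.
\item[(d)] For interior $x$, the variable $C_{x+R_1}$ determines $\si_x$. It determines $F_x(\si_x)$ up to $O(2^{-3R})$, and $F_x$ up to $O(1)$. Here we use $U(x+R_1)\ge U(x)+4R$ in range I. By \eqref{shift}, $H(C_x\mid C_{x+R_1})\lesssim2^{-R}$.
\end{enumerate}

\medskip

\noindent{\bf Step 4: Two independence statements.}

We first choose $j$, and temporarily display it as a superscript. If $\gamma_{j+1}\le\De$, then $(C_x^{j+1},\La_{j+1})$ determines $b^j$ and $F_x^j$ up to $O(2^{-7R})$. By \eqref{shift}, it determines $(C_x^j,\widehat Z_x^j)$ up to entropy $O(2^{-R})$.

For interior $x$, let $\mathcal E_j(x)$ be $H(\si_x\mid C_x^j)$, computed for each value of $\La_j$ and integrated over the event $\gamma_j\le\De$. Then $\mathcal E_j(x)\lesssim R$. Moreover, the integral of $I(\widehat Z^j_x;\si_x\mid C^j_x)$ over the same event is at most $\mathcal E_j(x)-\mathcal E_{j+1}(x)+O(2^{-R})$. Sum this over $1\le j\le2^R$ and over $x$. We find one $j$ for which, on average over the values of $\La_j$ with $\gamma_j\le\De$,
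\begin{equation}\label{indep1}
\sum_{x\text{ interior}}I(\widehat Z_x;\si_x\mid C_x)\lesssim R2^{-R}n/m.
\end{equation}

By Markov's inequality there is a value of $\La_j$, of probability at least $2^{-O(\De)}$, with the following properties. We have $\gamma_j\le\De$, and conditionally on this value we have \eqref{indep1}, \eqref{theta-entropy} and $H(\ck_j\mid P)\lesssim\e n$. \emph{We condition on this value from now on.} In particular $q,p,U,x_1,x_2,x_3$ are constants. The law of $V$ given $(P,\ck_j)$ is unchanged, and
\begin{equation}\label{T-entropy}
H(T\mid Z)\ge\log N-O(\al n).
\end{equation}

By (d),
\[
I(\xi;C_{x+R_1}\mid C_x)\le H(\xi\mid C_x)-H(\xi\mid C_{x+R_1})+O(2^{-R}).
\]
Since $H(\xi\mid C_x)\lesssim R$, the sum telescopes and gives
\begin{equation}\label{indep2}
\sum_{x\text{ interior}}I(\xi;C_{x+R_1}\mid C_x)\lesssim2^{-R}n/m.
\end{equation}
Call $x$ \emph{good} if it is interior and its terms in \eqref{indep1} and \eqref{indep2} are at most $2^{-4h}$. As $R=8h$, all but $O(\e^6n/m)$ steps are good.

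\medskip

\noindent{\bf Step 5: Non-concentration.}

For interior $x$, let $\fm_x$ be the sum of the following quantities.
\begin{enumerate}
\item $\fm(\xi\mid C_x)$, tested on intervals of length $2^{-r}$, or on strips of width $2^{-r}$ in range II.
\item $\fm(T\mid Z,T_x,\theta_{U(x)})$, tested on intervals of length $2^{-x-r}$.
\item In range I only, $\fm(\theta\mid Z,T_x,\theta_{U(x)})$, tested on intervals of length $2^{-U(x)-r}$.
\end{enumerate}
We claim that $\sum_x\fm_x\lesssim\e^6n/m$.

The first quantity is $O(2^{-\e r/2})$, by (b) and the defining property of $K_j$.

For the second, compare the law of $T_{x+m}$ given $(Z,T_x,\theta_{U(x)})$ with the law it would have if $T$ were uniform in $S(Z)\cap T_x$. By the chain rule, \eqref{T-entropy} and \eqref{theta-entropy}, the mean relative entropies sum to $O(\al n)$. If at most half of $[x,x+r)$ is exceptional, the comparison law gives each test interval mass at most $2^{-r/(3M)}$. By \eqref{KL}, these steps contribute $O(M\sqrt\al\,n/m)$. There are $O(\e^6n/m)$ other steps.

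For the third, let $D_x$ be the mean relative entropy of the present law of $\cg_{x+m}$ given $\cg_x$, with respect to its law before the conditioning in Step 4. By the chain rule,
\begin{equation}\label{Dsum}
\sum_xD_x\lesssim\De.
\end{equation}
The variable $\cg_{x+m}$ contains the next $\al m\le r$ digits of $\theta$. By \eqref{theta-frostman} and \eqref{KL}, the third quantity is $O((D_x+1)/(\al^2m))$. For large $m$ this proves the claim.

\medskip

\noindent{\bf Step 6: The position is locally uniform.}

Fix a good $x$, and write $C=C_x$. Take three copies of the whole sample that are conditionally independent given $(C,\widehat Z_x)$. Let $D^i$ and $\si^i$, for $i=0,1,2$, be their values of $C_{x+R_1}$ and $\si_x$. By conditional independence,
\begin{equation}\label{three-copies}
I(\xi;D^i,\si^0,\si^1,\si^2\mid C)\le I(\xi;D^i\mid C)+2I(\widehat Z_x;\si_x\mid C)\le3\cdot2^{-4h}.
\end{equation}

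Let $F=F_x(\si^0)$, computed for the line of copy $0$. By (d), $F$ is within $O(2^{-3R})$ of a function of $D^0$. The three lines share $\widehat Z_x$. So \eqref{transport} and (d) also give
\[
F=f_i+A_i\xi+O(2^{-3R})\qquad(i=1,2),
\]
where $f_i$ is a function of $(D^i,\si^0)$. To describe $A_i$, write $\si^i=(t^i,\theta^i)$, and put $s_i=2^x(t^0-t^i)$ and $\phi_i=2^{U(x)}(\theta^i-\theta^0)$. Then $A_i=(s_i,s_i\phi_i,\phi_i)$ in range I, and $A_i=s_i\,\mathrm{Id}$ in the other ranges.

Add to $F$ and $f_i$ an independent vector uniform in the unit cube. Let $\rho$ and $\rho_i$ be the resulting laws given $(C,\si^0,\si^1,\si^2)$. By \eqref{three-copies} and Pinsker's inequality, conditioning also on $\xi$ changes each of them by $O(2^{-2h})$ in total variation, on average. Therefore $\rho$ is, on average, within $O(2^{-2h})$ of the translate of $\rho_i$ by $A_i\xi$. By \eqref{three-copies} again, we may draw $\xi$ here from its law given $C$ alone. Comparing two independent draws $\xi,\xi'$, we conclude that translation by $A_i(\xi-\xi')$ changes $\rho$ by $O(2^{-2h})$ on average.

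Discard an event of probability $O(\fm_x+2^{-h/2})$, using (a) and Markov's inequality. Then we have:
\begin{enumerate}
\item $|s_1|,|s_2|\ge2^{-r}$, and $|\phi_1-\phi_2|\ge2^{-r}$ in range I.
\item The law of $\xi$ given $C$ gives each test set mass at most $1/100$.
\item The average change of $\rho$, taken over $\xi,\xi'$ only, is $O(2^{-3h/2})$.
\end{enumerate}
We can thus choose values of $\xi,\xi'$, and of a third draw $\xi''$ in range II, for which Lemma \ref{invariance} applies to $\rho$ with $s=O(r)$:
\begin{itemize}
\item In range I, take $a_i=A_i(\xi-\xi')$. The determinant of their first two coordinates is $s_1s_2(\phi_2-\phi_1)(\xi-\xi')^2$.
\item In range II, take $a_1=s_1(\xi-\xi')$ and $a_2=s_1(\xi-\xi'')$.
\item In range III, take $a_1=s_1(\xi-\xi')$.
\end{itemize}
The added vector changes the entropies by $O(1)$. Also, $(C,\si^0,[F]_{2^h})$ leaves $O(1)$ values for $W_x$. Hence
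\begin{equation}\label{uniform}
H([\Pi F_x(\si_x)]_1\mid W_x,\si_x)\ge kh-e_x,\qquad e_x=O\big(r+h\fm_x+h2^{-h/2}\big).
\end{equation}
Put $e_x=2h$ for the steps that are not good. By Steps 4 and 5, $\sum e_x\lesssim\e^5n$.

We record two consequences. First let $u=U(x+m)-U(x)$ and suppose $u\le m/\e$. Put $G_x=2m+u$ in range I, $G_x=2m$ in range II, and $G_x=m$ in range III. Given $W_{x+m}$ and $\si_x$, the vector $\Pi F_x(\si_x)$ lies in $O(2^{kh-G_x})$ unit cells, by \eqref{transport}. Moreover $(\tau_x,\si_x)$ determines $\tau_{x+m}$. So
\begin{equation}\label{gain}
H(W_{x+m}\mid W_x,\tau_{x+m})\ge G_x-e_x-O(1).
\end{equation}
Next, let $y_x=[2^{q_j+x}y(t_x)]_{2^h}$. The same count shows that in every step, whatever the value of $u$,
\begin{equation}\label{ygain}
H(y_{x+m}\mid W_x,T_{x+m})\ge m-e_x-O(1).
\end{equation}
Both bounds are trivial for steps that are not good.

\medskip

\noindent{\bf Step 7: Adding up the steps.}

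List $B_{x_0}$ and then the variables $W_x$ of ranges I, II and III, in order. At a change of range there are two entries with the same $x$, and the earlier has entropy $O(\De)$ given the later. This is because both are comparable to $B_x$ up to factors $2^{O(\De)}$ in each resolution. Let $W_x^*$ be the list up to $W_x$.

Let $W,W'$ be consecutive entries, with corresponding lists $W^*,W'^*$. Then
\[
H(W'^*\mid W')\le H(W^*\mid W)+H(W\mid W')-I(W^*;W'\mid W).
\]
Summing and using (c), we get $\sum_xI(W_x^*;W_{x+m}\mid W_x)\lesssim\De$. So we may condition on $W_x^*$ instead of $W_x$ in \eqref{gain} and \eqref{ygain}, after enlarging the $e_x$. We also absorb the $O(1)$ terms into the $e_x$. We still have
\begin{equation}\label{esum}
\sum_xe_x\lesssim\e^5n.
\end{equation}
By (a) and \eqref{gain}, if $U$ increases by at most $m/\e$ in the step, then
\begin{equation}\label{info}
I(Z;W_{x+m}^*\mid W_x^*)\ge G_x-e_x.
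\end{equation}

It remains to treat the places where $U$ grows faster. Scan range I from the left. If there is $x'>x$ in the range with $U(x')-U(x)\ge(x'-x)/\e$, take the largest such $x'$, call $[x,x']$ a \emph{jump} of size $v=U(x')-U(x)$, and continue from $x'$. Otherwise move on to $x+m$. Every step outside the jumps satisfies \eqref{info}. The sizes of the jumps sum to at most $n$, and their lengths sum to at most $\e n$. In Step 8 we show that
\begin{equation}\label{jumps}
\sum_{\text{jumps}}I(Z;W_{x'}^*\mid W_x^*)\ge\sum_{\text{jumps}}v-O(\e n).
\end{equation}

Assume this for the moment. Each value of $B_{x_0}$ confines $Z$ to a plank of area $O(2^{-2q-U(x_0)})$. Therefore
\[
I(Z;B_{x_0})\ge2q+U(x_0)-\log C_\nu-O(\De).
\]
By (b), the entire list has entropy $O(\e n)$ given $P$. The chain rule now gives
\begin{align*}
I(Z;P)&\ge2q+U(x_1)+2x_1+2(x_2-x_1)+(x_3-x_2)-\log C_\nu-O(\e n)\\
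&=2q+\big(U(x_1)+x_2\big)+x_3-\log C_\nu-O(\e n).
\end{align*}
Both $U(x_1)+x_2$ and $x_3$ are at least $n-q-O(\De)$. With \eqref{T-entropy}, we obtain $H(P)\ge2n+\log N-\log C_\nu-O(\e n)$. This is the theorem.

\medskip

\noindent{\bf Step 8: Proof of \eqref{jumps}.}

Fix a jump $[x,x']$ of size $v$. By construction $v\le c(x)-U(x)$, and so $x+v<x_3+m$. Let
\[
Z'=\big[\big(2^{q_j}\be,\ 2^{q_j+x}y(t_x)\big)\big]_{2^{h-v}}.
\]
Let $\widetilde W^*$ be a copy of $W_{x'}^*$, conditionally independent of it given $(Z,W_x^*)$. Define $0\le v'\le v$ by
\[
2^{-U(x)-v'}=\max\big\{|\theta_{U(x')}-\widetilde\theta_{U(x')}|,\ 2^{-U(x')}\big\}.
\]
Each of the two copies measures $d$ and $w(t_x,\cdot)$ at its own slope. By \eqref{transport}, subtracting the two measurements leaves $O(2^{2v'})$ values for $Z'$. Hence
\begin{equation}\label{jump1}
I(Z;W_{x'}^*\mid W_x^*)\ge I(Z;W_{x'}^*\mid\widetilde W^*)\ge H(Z'\mid W_{x'}^*)-O(\ZE v'+1).
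\end{equation}
The first inequality uses conditional independence. The second uses that $(Z,\widetilde W^*)$ and $(Z,W_{x'}^*)$ have the same law.

Let $D$ be the sum of the $D_z$ over the steps $z$ of the jump. By \eqref{theta-frostman} and \eqref{KL}, $\ZP(v'>\e v)\lesssim(D+1)/(\al\e v)$. By \eqref{Dsum}, it follows that $\sum_{\text{jumps}}(\ZE v'+1)\lesssim\e n$.

For $x'\le z\le x+v-m$, the variable $y_{z+m}$ has $O(1)$ values given $(Z',T_{z+m})$, and also given $W_{z+m}$. By \eqref{ygain}, $I(Z';W_{z+m}^*\mid W_z^*)\ge m-e_z-O(1)$. Summing over $z$ and using $m\le x'-x\le\e v$, we get
\begin{equation}\label{jump2}
H(Z'\mid W_{x'}^*)\ge v-O(\e v)-\sum_{x\le z<x+v}e_z.
\end{equation}

Call the jump \emph{bad} if the last sum exceeds $\e v$. It remains to show that the bad jumps have total size $O(\e n)$. Select a largest bad jump, discard all bad jumps whose intervals $[x,x+v]$ meet its interval, and repeat.

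If a selected jump has size $v$, then the jumps discarded with it lie in an interval of length $3v$. The leftmost of them has size at most $v$. By maximality, $U$ grows at average rate less than $1/\e$ from the right endpoint of that jump to any later scale. So the discarded jumps have total size $O(v/\e)$.

The selected intervals are disjoint, so \eqref{esum} shows that the selected sizes sum to $O(\e^4n)$. Thus the bad jumps have total size $O(\e^3n)$. Now \eqref{jump1} and \eqref{jump2} give \eqref{jumps}.
\end{proof}

\section{Two inequalities for transverse planks}\label{sec-gap}

\begin{lemma}\label{two-planks}
Let $\cw$ be a family of planks of shape $(a,b)$ over one interval, and let $b/a\le\si\lesssim1$. Consider the lines that lie in two members of $\cw$ whose orientations make an angle $\sim\si$. These lines can be covered by planks of two shapes, comparable to $(a,\si a)$ and $(b/\si,b)$, with total area $\lesssim ab\,\#\cw$.
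\end{lemma}

\begin{proof}
Divide the orientations into arcs of length $\sim\si$. For each arc, tile the space of lines by planks of shape $\sim(a,\si a)$ oriented along the arc. Assign a member of $\cw$ to each tile that meets it and whose arc is within $O(\si)$ of its orientation. Each member is assigned to $O(1)$ tiles. Each line in question lies in a tile to which both of its planks are assigned.

Suppose that $\mu$ members are assigned to a tile. If $\mu\ge\si a/b$, use the tile itself, whose area is $\lesssim\mu ab$. Otherwise use the intersections of those pairs that make an angle $\sim\si$. Each lies in a plank of shape $\sim(b/\si,b)$, and their total area is $\lesssim\mu^2b^2/\si\le\mu ab$.
\end{proof}

We recall Guth's endpoint form \cite{Guth} of the multilinear Kakeya inequality \cite{BCT}. Let $\mathbb T_1,\mathbb T_2,\mathbb T_3$ be finite families of cylinders of radius $1$ in $\ZR^3$. Suppose that the determinant of the directions is at least $\vartheta$ in absolute value whenever one cylinder is taken from each family. Then
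\begin{equation}\label{MK}
\int\prod_{i=1}^3\Big(\sum_{T\in\mathbb T_i}\mathbf 1_T\Big)^{1/2}\lesssim\vartheta^{-1/2}\prod_{i=1}^3(\#\mathbb T_i)^{1/2}.
\end{equation}
By repeating cylinders, this also holds with weights.

\begin{proposition}\label{three-ends}
Let $u\ge0$ and let $L$ be large. Let $\cw$ be a family of planks of shape $\sim(2^{-L},2^{-L-u})$ over subintervals of $[0,1]$ of length $2^{-L}$. Let $\nu$ be a probability measure on finitely many lines with $|Z|\lesssim1$. Suppose that $\nu(W)\le C_\nu a^2$ for all planks $W$ over $[0,1]$ of shape $(a,a)$ with $2^{-L-u}\le a\le1$. Suppose also that each line lies in three members of $\cw$ whose intervals, and whose orientations, are pairwise $\gtrsim2^{-\e L}$ apart. Then
\[
\log\#\cw\ge L+u-\tfrac13\min\{L,u\}-\log C_\nu-O(\e L).
\]
\end{proposition}

\begin{proof}
Let $G_1,G_2,G_3$ be the three planks, regarded as functions of $Z$. We restrict to a set of measure $2^{-O(\e L)}$ on which their positions and orientations vary by at most $2^{-20\e L}$. After a rotation, $G_i$ has orientation $(1,\theta_i)$ with $|\theta_i|\lesssim1$. Let $t_i$ be the left endpoint of its interval. Then $G_i$ determines $y(t_i)$, $d(\theta_i)$ and $w(t_i,\theta_i)$ up to $O(2^{-L})$, $O(2^{-u})$ and $O(2^{-L-u})$ respectively.

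Let $Z_x$ be the dyadic cell of side $2^{-x}$ containing $Z$, and let $f(x)=H(Z_x)$. For $0\le x\le L+u$,
\begin{equation}\label{f-lower}
f(x)\ge2x-c,\qquad0\le c=\log C_\nu+O(\e L).
\end{equation}
Put $x=\min\{L,u\}$ and $x'=\max\{L,u\}$, so that $x+x'=L+u$. We split $H(G_i)$ into three parts.

\smallskip

\noindent{\bf Coarse scales.} The plank $G_i$ confines $Z$ to an $O(2^{-x})$-tube in $\ZR^4$ with direction $N_i=(-t_i,1)\otimes(1,\theta_i)$. Let $\{i,j,k\}=\{1,2,3\}$. The functional $w(t_j,\theta_k)$ vanishes on $N_j$ and $N_k$, and it has size $\gtrsim2^{-2\e L}$ on $N_i$. So the $N_i$ span a volume $\gtrsim2^{-6\e L}$.

Project orthogonally onto the span of one such triple, and let $Q$ be the $2^{-x}$-cell containing the projection of $Z$. Let $\mu_i(Q)$ be the total probability of those $G_i$ whose projected tube meets $Q$. Then $I(G_i;Q)\ge-\ZE\log\mu_i(Q)$. By Jensen's inequality and \eqref{MK},
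\[
H(Q)+\tfrac12\sum_i\ZE\log\mu_i(Q)\le\log\sum_Q\prod_i\mu_i(Q)^{1/2}\lesssim\e L.
\]
Hence $\sum_iH(Q\mid G_i)\le H(Q)+O(\e L)$. The pair $(Q,G_i)$ leaves $O(1)$ values for $Z_x$, and $H(Q)\le f(x)+O(1)$. It follows that
\begin{equation}\label{coarse}
\sum_iI(G_i;Z_x)\ge2f(x)-O(\e L).
\end{equation}

\noindent{\bf Middle scales.} Any two of the planks leave $2^{O(\e L)}$ values for $Z_{x'}$. To see this, use $(w,d)$ at two slopes if $u\ge L$, and use $(y,w)$ at two times if $u<L$. This remains true if the $G_i$ are resampled independently given $Z_{x'}$. Mutual information is subadditive for conditionally independent variables. Averaging over the three pairs gives
\begin{equation}\label{middle}
\sum_iI(G_i;Z_{x'}\mid Z_x)\ge\tfrac32\big(f(x')-f(x)\big)-O(\e L).
\end{equation}

\noindent{\bf Fine scales.} The functionals $w(t_i,\theta_i)=(1,t_i)\otimes(-\theta_i,1)$ span a volume $\gtrsim2^{-6\e L}$, for the same reason as the $N_i$. So $Z_{x'}$ and the three planks leave $2^{x+O(\e L)}$ values for $Z_{L+u}$. Resampling given $Z_{L+u}$, we obtain
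\begin{equation}\label{fine}
\sum_iI(G_i;Z_{L+u}\mid Z_{x'})\ge f(L+u)-f(x')-x-O(\e L).
\end{equation}

Add \eqref{coarse}, \eqref{middle} and \eqref{fine}, and then use \eqref{f-lower}:
\begin{align*}
3\log\#\cw&\ge\tfrac12f(x)+\tfrac12f(x')+f(L+u)-x-O(\e L)\\
&\ge3(L+u)-x-2c-O(\e L).\qedhere
\end{align*}
\end{proof}

\section{The two-ends inequality}\label{sec-main}

Fix $\e$, and fix $\pi\in\{\e,1/3\}$. Define the \emph{cost} of a plank of shape $(a,b)$ to be $ab(a/b)^\pi$. The cost of a family is the sum of the costs of its members.

\subsection{One block of scales}

Let $J$ be a dyadic interval. Its \emph{children} are its dyadic subintervals of length $2^{-L}|J|$. Let $\cl'$ be a finite set of lines. Suppose that each $\ell\in\cl'$ has a set $S(\ell)$ of $N$ children, and a subset $Y(\ell)$ with at least $\tau N$ members. Let $\cw$ be a family of planks of one shape $(a,b)$ over children of $J$. Suppose that for each $J'\in Y(\ell)$, the line $\ell$ lies in a chosen member of $\cw$ over $J'$.

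We consider two cases, each with an exponent $\Gamma$.
\begin{enumerate}
\item[{\bf A.}] After rescaling $J$ to $[0,1]$, all $S(\ell)$ are $M$-branching outside a common set of at most $\e^{12}L$ scales. Put $\Gamma=\pi$.
\item[{\bf B.}] We have $N\le2^{\e L}$, and every interval of length $2^{-\e L}|J|$ meets at most $2^{-\eta\e L/2}N$ members of $S(\ell)$. Put $\Gamma=4/3-\pi$.
\end{enumerate}

\begin{proposition}\label{block}
There are $K,L_0$, depending only on $\e,\eta,M$, such that the following is true for $L\ge L_0$. The set $\cl'$ is a union of sets $\cl'_0$ and $\cl'_u$, for integers $u\ge10L/\e$, with these properties.
\begin{enumerate}
\item $\cl'_0$ is covered by planks over $J$ of $O_\e(L^2)$ shapes, with total cost at most $\tau^{-K}2^{(\Gamma+O(\e))L}\cost(\cw)/N$.
\item $\cl'_u$ is covered by planks over $J$ of two shapes, with total cost at most $2^{-\e u/2}\cost(\cw)/N$.
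\end{enumerate}
The possible shapes depend only on $a,b,L,u,\e$, and all sides are at least $b$.
\end{proposition}

\begin{proof}
Let $\al$ be given by Theorem \ref{branching} for $(\e^2,M)$. Put $\eta'=\min\{\al,\eta\e/4\}$ and $K=4/\eta'$. If $\tau\le2^{-\eta'L}$, take $\cl'_0=\cl'$ and use the extensions of the planks. So assume $\tau>2^{-\eta'L}$.

For $u\ge10L/\e$, let $\cl'_u$ consist of the lines that have two chosen planks at an angle $\sim2^ub/a$. Extend the planks to $J$ and apply Lemma \ref{two-planks}. The eccentricity drops by a factor $\sim2^u$, so the cost is $\lesssim2^{2L-\pi u}\cost(\cw)$. Since $N\le2^L$, this gives (2).

For each remaining line, all the angles are $\lesssim2^{10L/\e}b/a$. We attach to the line a number $\si\in[b/a,1]$.

In case {\bf A}, take $\si=\min\{1,2^{10L/\e}b/a\}$.

In case {\bf B}, the set $Y(\ell)$ contains $\gtrsim2^{\eta\e L/4}$ children that are $2^{-\e L}|J|$-separated. Color a pair of them by the integer part of $\log_+(\text{angle}\cdot a/b)/(\e L)$. There are $O(\e^{-2})$ colors, so Ramsey's theorem gives a monochromatic triple. Keep only these three planks. For some $\si$ among $O(\e^{-2})$ values, either their pairwise angles are $\lesssim\si$ and $\gtrsim2^{-\e L}\si$, or $\si\le2^{\e L}b/a$ and their pairwise angles are $\lesssim\si$.

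Group the lines according to $\si$, and according to an arc of length $O(\si)$ containing the relevant orientations. For each group, stretch $\ZR^2$ by $1/\si$ across the arc. Then dilate so that the planks have shape $\sim(2^{-L},2^{-L-u})$, where $2^u\sim\si a/b$, and rescale $J$ to $[0,1]$. Subdivide the group by unit cubes in the space of lines, and translate each cube to the origin. A member of $\cw$ is used in $O_\e(1)$ groups.

It suffices to cover one group. Let $\cw'$ be its family of planks, with total area $\mathcal A\sim2^{-2L-u}\#\cw'$, and put $n'=L+u$. Note that $n'\lesssim L/\e$. Keep one line from each $2^{-n'}$-cell in $\ZR^4$. A cover of these representatives gives a cover of the group after enlarging the planks by a constant factor. Let $\nu$ be the uniform measure on any nonempty set of representatives.

In case {\bf A}, subdivide each child into $2^u$ intervals. The resulting shadings satisfy the hypotheses of Theorem \ref{branching} with parameter $\e^2$, at scale $2^{-n'}$. Over these intervals the lines meet $O(2^{2u}\#\cw')$ cubes. Hence the best constant $C_\nu$ satisfies
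\[
C_\nu^{-1}\le\Theta:=2^{O(\e L)}\mathcal A/N.
\]

In case {\bf B}, apply Proposition \ref{three-ends}. If $\si\le2^{\e L}b/a$, first enlarge the planks to have square cross-section and assign them transverse orientations, at a loss of $2^{O(\e L)}$. The best constant for square planks satisfies
\[
C_\nu^{-1}\le\Theta:=2^{L+\min\{L,u\}/3+O(\e L)}\mathcal A/N.
\]

In both cases, every nonempty set of representatives has a proportion $\gtrsim\operatorname{area}(W)/\Theta$ of its members in some plank $W$, which is square in case {\bf B}. Select such planks greedily. There are $2^{O(n')}$ representatives, so we obtain a cover of total area $O(n'\Theta)$.

Finally, undo the changes of variables and round the sides up to powers of two. This leaves $O_\e(L^2)$ shapes. In case {\bf A}, the eccentricities are $\lesssim2^{n'}/\si\sim2^La/b$, which contributes a factor $2^{\pi L}$ to the cost. In case {\bf B}, they are $\lesssim1/\si\sim2^{-u}a/b$, and
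\[
\tfrac13\min\{L,u\}-\pi u\le(\tfrac13-\pi)L.
\]
This proves (1).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

After a finite decomposition, a rotation and a dilation, the lines are graphs over $[0,1]$ with $|Z|\lesssim1$. Either hypothesis on $\cl$ implies that a plank over $[0,1]$ of shape $(a,b)$, with $b\ge\de$, contains $\lesssim ab\de^{-2}$ lines. We regard $Y(\ell)$ as a set of dyadic $\de$-intervals.

\medskip

\noindent{\bf Step 1: Decomposing the scales.}

Let $\eta=\min\{\e/2,\e_2/4\}$, and let $B$ be a large integer depending on $\eta$. We may assume that $B$ divides $n$. By the usual pigeonholing, from the finest scale upwards, we pass to subsets of $\cl$ and of the shadings with the following properties.
\begin{enumerate}
\item We retain a proportion $\gtrsim\de^\eta$ of each surviving shading, and of $\sum|Y(\ell)|$.
\item There is a function $g$ on $B\ZZ\cap[0,n]$ such that every shading meets exactly $2^{g(x)}$ dyadic $2^{-x}$-intervals, and is equally distributed among them.
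\end{enumerate}

Put $G(x)=g(x)-\eta x$. Call $x$ a \emph{record} if $G(x')\ge G(x)$ for all $x'\ge x$. Let $x_*$ be the first record. It minimizes $G$, so $g(x_*)\le\eta x_*$. The two-ends condition gives $G(x)>0$ for $x\ge\e_1n$. Hence $x_*\le\e_1n$.

A \emph{gap} is an interval $[x,x']$ between consecutive records. In a gap,
\begin{equation}\label{gap}
g(z)-g(x)\ge\eta(z-x)\quad(x\le z\le x'),\qquad g(x')-g(x)\le\eta(x'-x)+B.
\end{equation}
For the second inequality, note that either $x'=x+B$ or $G(x')<G(x+B)$.

Define $M_1=2B$ and $M_{i+1}=L_0/\e$. Here $L_0$ is given by Proposition \ref{block} for $M=M_i+B+\lceil1/\eta\rceil$, and is taken large in terms of $M$ and the corresponding $K$. There is $i\le\e^{-13}$ such that the gaps with length in $[M_i,M_{i+1})$ have total length at most $\e^{13}n$. Fix this $i$, together with its $M,K,L_0$. Call these gaps \emph{medium}, and call the gaps of length at least $M_{i+1}$ \emph{long}.

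We partition $[0,n]$ into \emph{blocks}: the interval $[0,x_*]$, the long gaps, and the remaining intervals between them. By \eqref{gap}, each long gap is in case {\bf B}.

Call a remaining interval \emph{negligible} if it is shorter than $L_0$, or if medium gaps fill more than a proportion $\e^{12}/2$ of it. The negligible blocks have total length $O(\e n)$. Every other remaining interval is in case {\bf A}. Indeed, a scale outside the medium gaps is followed within distance $M_i$ by a record, and $g$ increases by at least $1$ within a further distance $B+1/\eta$.

\medskip

\noindent{\bf Step 2: Lengthening the segments.}

A \emph{segment at scale $x$} is a pair $(\ell,J)$, where $J$ is a dyadic $2^{-x}$-interval that meets the shading of $\ell$. At each endpoint $x$ of a block, starting from $x=n$, we construct a family $\cw_x$ of planks of one shape. It covers a proportion $\omega_x>0$ of the segments at scale $x$. Put
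\[
\Phi_x=\omega_x^{-K}\cost(\cw_x).
\]
At $x=n$ we cover all segments by planks of shape $\sim(\de,\de)$. Since $E_\cl$ meets $O(\de^{-3}|E_\cl|)$ cubes, $\Phi_n\lesssim\de^{-1}|E_\cl|$.

Consider a block $[x,x+L]$, and let $N=2^{g(x+L)-g(x)}$. Using the extensions of the planks always gives $\omega_x\ge\omega_{x+L}$, and hence
\begin{equation}\label{trivial}
\Phi_x\lesssim2^{2L}\Phi_{x+L}.
\end{equation}
We use this for $[0,x_*]$ and for the negligible blocks.

For any other block, pigeonhole a dyadic $\tau\in[2^{-L},1]$ with the following property. The segments at scale $x$ that have between $\tau N$ and $2\tau N$ covered children form a proportion $\gtrsim\omega_{x+L}/(\tau L)$ of all segments at scale $x$. Apply Proposition \ref{block} to these segments, over each $J$.

Now select one shape. Either some shape from part (1) covers a proportion $\gtrsim_\e L^{-2}$ of these segments, or for some $u$ a shape from part (2) covers a proportion $\gtrsim u^{-2}$. Let $\cw_x$ consist of the planks of this shape. The factor $\tau^{-K}$ in the cost is cancelled by the factor $\tau^{-1}$ in $\omega_x$. The powers of $L$ and $u$ are absorbed because $L_0$ is large in terms of $K$. Thus
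\begin{equation}\label{iterate}
\Phi_x\le2^{(\Gamma+O(\e))L}N^{-1}\Phi_{x+L}.
\end{equation}

\medskip

\noindent{\bf Step 3: Conclusion.}

At $x=0$ the non-concentration of the lines gives $\omega_0\de^2\#\cl\lesssim\cost(\cw_0)$, so $\de^2\#\cl\lesssim\Phi_0$. Let $F$ be the total length of the long gaps. Multiplying \eqref{trivial} and \eqref{iterate} over all blocks, and using $g(x_*)\le\eta n$, we get
\[
|E_\cl|\gtrsim2^{-\Xi-O(\e n)}\,\de^32^{g(n)}\#\cl,\qquad\Xi=2x_*+(\tfrac43-\pi)F+\pi(n-F-x_*).
\]
The quantity $\de^32^{g(n)}\#\cl$ is $\gtrsim\de^\eta$ times the original $\sum|Y(\ell)|$. By \eqref{gap},
\[
F+x_*\le n-g(n)+O(\e n)\le\log(1/\la)+O(\e n).
\]
Therefore
\begin{equation}\label{Xi}
\Xi\le(\tfrac43-2\pi)\log(1/\la)+\pi n+(\tfrac23+\pi)x_*+O(\e n).
\end{equation}
Recall that $x_*\le\e_1n$. The choice $\pi=\e$ gives the factor $\la^{4/3}$, and the choice $\pi=1/3$ gives $\la^{2/3}\de^{1/3}$. After renaming $\e$, this is \eqref{main-est}.\qed

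\smallskip

The two-ends condition was used only to bound $x_*$. In general we may take $\eta=\e/2$ and use $x_*\le\log(1/\la)+O(\e n)$. Then \eqref{Xi} with $\pi=\e$ gives $|E_\cl|\gtrsim\de^{O(\e)}\la^2\sum|Y(\ell)|$, which is the Kakeya maximal estimate.

\subsection{Proof of Corollary \ref{cor}}

Fix $0<s'<s$ and a small $\e$, and cover $E$ by sufficiently small balls. The standard pigeonholing over scales (see \cite{Wolff}) gives a dyadic $\de$ and $\gtrsim\de^{-2+\e}$ lines with $\de$-separated directions, such that the balls of radius $\sim\de$ meet each line in a set of $s'$-dimensional Hausdorff content $\gtrsim\de^\e$.

By the discrete Frostman lemma, these sets contain shadings that are $\la$-dense with $\la=\de^{1-s'+O(\e)}$, and are $(\sqrt\e,s'\sqrt\e/2)$-two-ends. By Theorem \ref{main}, the number of balls of radius $\sim\de$ is
\[
\gtrsim\de^{-3+O(\sqrt\e)}\la^2\max\{\la,\de/\la\}^{1/3}=\de^{-(1+2s'-\frac13\min\{s',1-s'\})+O(\sqrt\e)}.
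\]
Let $\e\to0$ and $s'\to s$.\qed

\section{Appendix: sharpness}

A two-ends shading necessarily has density $\gtrsim\de^{1-\e_2}$. The next proposition therefore covers all densities.

\begin{proposition}\label{example}
Let $0<\e_2<\e_1<1$ and $\de^{1-\e_2}\le\la\le1$, with $\de$ small. There are lines in $\ZR^3$ with $\de$-separated directions, and an $(\e_1,\e_2)$-two-ends shading of density $\sim\la$, such that
\[
|E_\cl|\lesssim\de^{-O(\e_2)}\la\max\{\la,\de/\la\}^{1/3}\sum_\ell|Y(\ell)|.
\]
\end{proposition}

\begin{proof}
Let $Q\sim\de^{-\e_2}$ be an integer, and put $r=\la/Q$. First suppose that $r\le\de^{1/2}$, and put $\rho=\de/r\ge r$. Let $\mathsf A(N)=N^{-1}\ZZ\cap[0,1/Q]$, and set
\[
N_0=\rho^{-2/3},\qquad N_1=(\rho/r)^{1/2},\qquad N_2=\rho^{-1/3},\qquad N_3=\rho^{-1}.
\]
Consider the lines $y=\frac{f-e}2+\be t$, $z=c+\frac{f+e}2t$, where
\[
(c,f,\be,e)\in\big(\mathsf A(N_0)^3\times\{0\}\big)+\rho\,\mathsf A(N_1)^4+r\big(\mathsf A(N_2)^3\times\mathsf A(N_3)\big).
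\]
There are at least $Q^{-11}\de^{-2}$ choices of the three summands. Shade each line where $|t-t_0|\le r$ for some $t_0\in Q^{-1}\ZZ\cap[0,1]$. This shading is two-ends and has density $\sim\la$.

Along a line, $w:=z+ty$ equals $c+ft+\be t^2$, and $w'=2y+e$. Since $|e|\lesssim\rho$, on the shading we have
\[
w(t)-2(t-t_0)y(t)=w(t_0)+O(\de).
\]
For fixed $t_0$, the number $w(t_0)$ takes $Q^{O(1)}N_0N_1N_2$ values. Also, $y(t)$ lies within $O(r)$ of one of $Q^{O(1)}N_0N_1$ values. Hence
\[
|E_\cl|\le Q^{O(1)}\cdot r\cdot rN_0N_1\cdot\de N_0N_1N_2=Q^{O(1)}r^2\rho^{1/3}.
\]

We now separate the directions. Let $t_*=2^{1/3}$. We claim that the points $(y,w)(t_*)$ are $\gtrsim\de$-separated. Let $(c,f,\be)$ be a nonzero integer vector of norm $O(N)$. Taking norms in $\ZZ[t_*]$ gives
\[
|c+ft_*+\be t_*^2|\gtrsim N^{-2},\qquad|c+ft_*+\be t_*^2|+|f+2\be t_*|\gtrsim N^{-1/2}.
\]
For the second bound, note that both complex conjugates of $2c-ft_*+2\be t_*^2$ are at most a constant times the left side. Now compare two lines.
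\begin{itemize}
\item If their first summands differ, these contribute $\gtrsim N_0^{-3/2}=\rho$ to the distance. The other summands contribute $O(\rho/Q)$.
\item If the first summands agree and the second differ, then by Roth's theorem the second contribute $\gtrsim\rho N_1^{-2}Q^{-1/2}=rQ^{-1/2}$, with a constant depending on $\e_2$. The third contribute $O(r/Q)$.
\item If only the third summands differ, then either $w(t_*)$ changes by $\gtrsim rN_2^{-3}=\de$, or only $e$ changes and $y(t_*)$ changes by $\gtrsim\de$.
\end{itemize}
This proves the claim.

The projective map $(t,y,z)\mapsto(1,y,z)/(t_*-t)$ is bi-Lipschitz near our configuration. It sends each line to a line with slope $(y,z)(t_*)$. After discarding all but a constant proportion of the lines, the directions are $\de$-separated, and $\sum|Y(\ell)|\ge Q^{-O(1)}r$. This proves the proposition when $r\le\de^{1/2}$.

If $r>\de^{1/2}$, take the example above with $r^2$ in place of $\de$ and with the same $Q$. Compress it transversally by the factor $\si=\de/r^2$. Then take $\sim\si^{-2}$ sheared copies whose directions lie in separated $\si$-caps. The union has volume at most $Q^{O(1)}r^{7/3}$, while $\sum|Y(\ell)|\ge Q^{-O(1)}r$.
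\end{proof}

\end{document}
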